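\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calH}{\mathcal H}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Viscous-scale shear flows and anomalous dissipation of helicity for the unforced 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
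\maketitle

\begin{abstract}
We prove that the viscous dissipation of helicity need not vanish in the inviscid limit of the 3D Navier-Stokes equations, with no force and with an initial datum independent of the viscosity. On the torus this happens for generic $2+\frac12$-dimensional data in $H^s$, $\frac12\le s<\sqrt3-1$. On the whole space we show that the Onsager-type exponent $2/3$ is the exact threshold for this anomaly.
\end{abstract}

\section{Introduction}

Smooth ideal flows in three dimensions have a second quadratic invariant besides the energy. It is the helicity
\[
\calH(u)=\int u\cdot\curl u\,dx,
\]
which measures the linkage of vortex lines \cite{Mo}. The theory of helical turbulence assumes that the dissipation of helicity, like that of energy, survives the inviscid limit \cite{BFLLM,CCE}. To state this zeroth law for helicity, consider the unforced Navier-Stokes equations on $\bbT^3=(\bbR/2\pi\bbZ)^3$ or on $\bbR^3$:
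\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\rd_tu^\nu+u^\nu\cdot\nb u^\nu+\nb p^\nu=\nu\Delta u^\nu,\\
&\dv u^\nu=0,\qquad u^\nu(0)=u_0.
\end{aligned}
\right.
\end{equation}
The natural space for $\calH$ is $H^{1/2}$. By a solution we mean the Fujita--Kato solution in $C_tH^{1/2}\cap L^2_tH^{3/2}$, which is unique and is smooth for $t>0$. Its vorticity $\omega^\nu=\curl u^\nu$ satisfies the helicity balance
\begin{equation}\label{balance}
\calD^\nu(t):=2\nu\int_0^t\!\!\int\omega^\nu\cdot\curl\omega^\nu\,dx\,dt'=\calH(u_0)-\calH(u^\nu(t)).
\end{equation}
The question is whether $\calD^\nu(t)$ can fail to tend to zero with $\nu$ when $u_0$ is fixed. Diffusion alone cannot do this, since the heat flow satisfies
\begin{equation}\label{heat}
\lim_{\nu\to0}\calH(e^{\nu t\Delta}u_0)=\calH(u_0)\qquad\text{for all }u_0\in H^{1/2}.
\end{equation}

\medskip

\noindent Our first result gives a positive answer on the torus. Let $X^s$ be the space of divergence-free fields in $H^s(\bbT^3)$ which do not depend on $x_3$. Their solutions are global.

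\begin{theorem}\label{thm:torus}
Let $\frac12\le s<\sqrt3-1$. For all $u_0$ in a dense $G_\delta$ subset of $X^s$ and all $t>0$,
\begin{equation}\label{anomaly}
\limsup_{\nu\to0}\calD^\nu(t)=+\infty,\qquad\liminf_{\nu\to0}\calD^\nu(t)=-\infty.
\end{equation}
In particular, $\calD^\nu(t)$ takes any given real value along some sequence $\nu\to0$. For the same data, $u^\nu$ converges in $C([0,t];L^2)$ as $\nu\to0$, and $\nu\int_0^t\nrm{\nb u^\nu}_{L^2}^2\,dt'\to0$.
\end{theorem}

Thus the helicity anomaly occurs without an energy anomaly, and by \eqref{heat} it is a nonlinear effect. Our second result finds the uniform regularity which rules it out on $\bbR^3$.

\begin{theorem}\label{thm:space}
Let $T>0$ and consider \eqref{NS} on $\bbR^3$.
\begin{enumerate}
\item[(i)] Let $u_0\in H^{1/2}$. If a family of solutions $u^\nu$ on $[0,T]$ is bounded in $L^3_tB^\sigma_{3,\infty}$ for some $\sigma>2/3$, then $\calD^\nu\to0$ uniformly on $[0,T]$ as $\nu\to0$.
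\item[(ii)] There is $u_0\in H^{1/2}$ whose solutions exist on $[0,T]$ for all $\nu\in(0,1]$ and satisfy
\[
\sup_{0<\nu\le1}\ \sup_{t\le T}\big(\nrm{u^\nu(t)}_{B^\sigma_{3,\infty}}+\nrm{u^\nu(t)}_{C^\alpha}\big)<\infty\qquad\text{for all }\sigma<\tfrac23,\ \alpha<1,
\]
and such that every $f\in C([0,T])$ with $f(0)=0$ is the uniform limit of $\calD^\nu$ along some sequence $\nu\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Weak Euler solutions conserve helicity above the exponent $2/3$ \cite{CCFS}, and sufficient conditions for conservation in the inviscid limit are given in \cite{BT}. Part (i) is a simple statement of this kind, proved by the method of \cite{CET,DE}. In the other direction, Giri, Kwon and Novack \cite{GKN} constructed weak Euler solutions with a prescribed generalized helicity, by convex integration and not through a viscous limit. The examples of anomalous dissipation in \cite{BD,CP} concern the energy and use a force. We know of no earlier example of a helicity anomaly for \eqref{NS}.
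\end{remark}

\begin{remark}
The main idea comes from Jeong and Yoneda \cite{JY}. They let a shear of wavelength $\sqrt\nu$ advect the vertical velocity of a $2+\frac12$-dimensional flow, compare the result with an explicit ansatz, and obtain enhanced dissipation of energy for data depending on $\nu$. For an exactly parallel shear, the helicity equals that of the heat flow. We therefore localize the shear and give it an asymmetric profile. To reach a fixed datum, we also place it on an arbitrary analytic flow.

The shear is then no longer an exact solution, and its gradient is very large. We control it in coordinates that follow the mean flow, as in \cite{AM,Ch}, with a decreasing radius of analyticity, as in \cite{LO,SC}. The gluing of distant pieces in Section \ref{sec:space} follows \cite{BL}. The last assertion of Theorem \ref{thm:torus} is in the spirit of \cite{Ga}.
\end{remark}

\begin{remark}
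In both theorems the anomalous helicity sits at the scale $\sqrt\nu$. We do not claim that the limiting Euler solution has a non-constant helicity. The proof of Theorem \ref{thm:space}(ii) uses the infinite volume of $\bbR^3$, and we do not know whether the exponent $\sqrt3-1$ on the torus is optimal.
\end{remark}

\medskip

\noindent\textbf{Notations.} Both $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$. In Section \ref{sec:torus}, the constant may depend on $T$ and on the background datum, but not on the parameters $\beta,h,\mu$. The $L^2$ inner product is $\brk{\cdot,\cdot}$, and $\hat f(k)$ is the coefficient of $e^{ik\cdot x}$ in a periodic function $f$.

\section{Proof of the theorem on the torus}\label{sec:torus}

For $u=(v,\theta)$ independent of $x_3$, the system \eqref{NS} becomes
\begin{equation}\label{reduced}
\rd_tv+v\cdot\nb v+\nb p=\nu\Delta v,\quad\dv v=0,\qquad\rd_t\theta+v\cdot\nb\theta=\nu\Delta\theta
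\end{equation}
on $\bbT^2$. With $\curl v=\rd_1v_2-\rd_2v_1$, integration by parts gives
\begin{equation}\label{hel2D}
\calH(u)=4\pi\int_{\bbT^2}\theta\curl v\,dx.
\end{equation}

We use the following classical facts; see \cite{MB} for the two-dimensional theory. For $\nu>0$, \eqref{reduced} is globally well posed in $H^s$, $s\ge\frac12$, with continuous dependence on the datum and on $\nu$. For smooth data, all Sobolev norms are bounded on $[0,T]$ uniformly in $\nu\le1$, and the solutions converge to the smooth Euler solution. If $v(0)$ is a trigonometric polynomial, then $v(t)$ is holomorphic and bounded in a complex strip, with width and bound independent of $t\le T$ and $\nu\le1$. This last fact is the Gevrey energy estimate of \cite{LO}, in which the viscous term has the good sign.

\subsection{Choice of the shear}

Fix $T>0$ and a divergence-free trigonometric polynomial $\bar v_0$, with solution $\bar v$. We take a small $\beta>0$ and integers $\mu$ and $1/h$ such that
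\begin{equation}\label{param}
h\le\beta^4,\qquad\mu^{-1}\le\beta^4,\qquad\nu=h^2/\mu^2.
\end{equation}
The field $\bar V(t,x)=\mu\bar v(t,x/\mu)$ solves the 2D Navier-Stokes equations with viscosity $h^2$ on $\bbT_\mu=(\bbR/2\pi\mu\bbZ)^2$. Let $\bar X(t,a)$ be its flow.

Fix a real Schwartz function $E$ on $\bbR^2$ with Fourier support in the unit disc, such that
\[
\int E\,dx=0,\qquad\int E^2(\rd_1E)^2\,dx=\frac23.
\]
We also write $E$ for its periodization on $\bbT_\mu$. The profile of the shear is the following solution of the heat equation:
\[
Q(\tau,y)=e^{-\tau}\cos y+e^{-4\tau}\sin2y.
\]
The divergence-free field
\[
w_0=\beta h\,(\rd_2,-\rd_1)\Big[E(x)\Big(\sin\frac{x_2}h-\frac12\cos\frac{2x_2}h\Big)\Big]
\]
equals $\beta E\,Q(0,x_2/h)e_1$ up to $O(h)$. Let $V$ be the solution with viscosity $h^2$ and datum $\bar V(0)+w_0$, and let $\phi$ solve
\[
\rd_t\phi+V\cdot\nb\phi=h^2\Delta\phi,\qquad\phi(0)=E.
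\]
Finally, set $N(t)=|\rd_1\bar X(t,0)|^2$, $\tau(t)=\int_0^tN$, $\Gamma_0(t)=\int_0^tN^{-1}$ and
\begin{equation}\label{G}
\calG(t)=\int_0^t\frac{\Gamma_0(t')}{N(t')}\Big(e^{-2\tau(t)-4\tau(t')}-e^{-8\tau(t)+2\tau(t')}\Big)dt'.
\end{equation}
The integrand is positive for $0<t'<t$, and $N,N^{-1}\lesssim1$. Hence for each $t_0>0$, $\calG$ has a positive lower bound on $[t_0,T]$ which does not depend on the parameters.

\begin{proposition}\label{prop}
If $\beta$ is small enough and \eqref{param} holds, then for $t\in[0,T]$ we have $\nrm{V-\bar V}_{L^2}\lesssim\beta$ and
\[
\int_{\bbT_\mu}\phi\curl V\,dx=-\frac{\beta^3}h\big(\calG(t)+O(\beta^{1/2})\big).
\]
\end{proposition}

It is essential that $h$ may tend to zero with $\beta$ fixed. A direct energy estimate would lose a factor $e^{C\beta/h}$. The next three subsections prove the proposition.

\subsection{Choice of coordinates}

Let $\Pi$ be the projection on the modes $k\in\mu^{-1}\bbZ^2$ with $|k_1|,|k_2|\le1/(2h)$, and let $\mathbb P$ be the Leray projection. The unknowns are two periodic vector fields $U(t,a)$ and $\xi(t,a)$. From them we define
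\begin{gather*}
X=\bar X+\xi,\qquad J=DX,\qquad M=\operatorname{adj}J,\qquad G=MM^{\mathsf T},\\
b=\Pi\mathbb P(MU),\qquad c=(1-\Pi)\mathbb P(MU).
\end{gather*}
In two dimensions the adjugate $M$ is linear in $J$. We consider
\begin{equation}\label{system}
\left\{
\begin{aligned}
&\rd_t\xi=\bar V(X)-\bar V(\bar X)+Jb,\\
&\rd_tU+c\cdot\nb U+D\bar V(X)U+M^{\mathsf T}\nb p=h^2\dv(G\nb U),\\
&-\dv(G\nb p)=\dv(MF),
\end{aligned}
\right.
\end{equation}
with $\xi(0)=0$ and $U(0)=w_0$, where
\[
F=c\cdot\nb U+(MU)\cdot\nb(Jb)+2D\bar V(X)U.
\]

We first check that a smooth solution of \eqref{system} describes $V$. The map $Z=\bar X^{-1}\circ X$ solves $\rd_tZ=b\cdot\nb Z$ with $Z(0)=\mathrm{id}$, and $\dv b=0$. So $X$ is an area-preserving diffeomorphism and $M=J^{-1}$. In the variable $a$, the gradient and divergence in $x=X(t,a)$ are $M^{\mathsf T}\nb$ and $\dv(M\,\cdot)$.

Let $w,w_b,w_c$ be the compositions of $U,Jb,Jc$ with $X^{-1}$. The fields $w_b,w_c$ are divergence-free, and in the variable $x$ we have
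\begin{gather*}
\rd_tw+(\bar V+w_b+w_c)\cdot\nb w+w\cdot\nb\bar V+\nb p=h^2\Delta w,\\
-\Delta p=\dv(w_c\cdot\nb w+w\cdot\nb w_b+2w\cdot\nb\bar V).
\end{gather*}
If $\dv W=0$, then $\dv(W\cdot\nb w)=W\cdot\nb\dv w+\dv(w\cdot\nb W)$. It follows that
\[
\big(\rd_t+(\bar V+w_b)\cdot\nb-h^2\Delta\big)\dv w=0,
\]
and so $\dv w=0$. Hence $MU=b+c$ and $w=w_b+w_c$. By uniqueness for the 2D Navier-Stokes equations, $V=\bar V+w$.

\subsection{Analytic estimate}

We use the even, subadditive symbols
\[
\Lambda(k)=|k_1|+\operatorname{dist}(k_2,h^{-1}\bbZ)+h|k_2|,\qquad\Lambda_0(k)=|k_1|+(1+h)|k_2|.
\]
The first one is of order one on the spectrum of $w_0$. With $\rho(t)=2-t/T$, put
\[
\nrm f_\sigma=\nrm{(1+\Lambda)^\sigma e^{\rho\Lambda}f}_{L^2(\bbT_\mu)},\qquad|f|_\sigma=\nrm{(1+\Lambda_0)^\sigma e^{\rho\Lambda_0}f}_{L^2(\bbT_\mu)}.
\]
We have $\nrm f_\sigma\le|f|_\sigma$, with equality if $f=\Pi f$.

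\begin{lemma}\label{lem:analytic}
For small $\beta$, \eqref{system} has a smooth solution on $[0,T]$, and
\[
\nrm U_4+\nrm{\rd_tU}_2\lesssim\beta,\qquad|\xi|_5+|\rd_t\xi|_4\lesssim\beta^{1/2}.
\]
\end{lemma}

\begin{proof}
We begin with three properties of the norms.

\emph{Products.} If $k_2=n/h+k'$ with $|k'|\le1/(2h)$, then $\Lambda(k)\ge|k_1|+|k'|+|n|/2$. Thus $\mu^{-2}\sum_k(1+\Lambda)^{-4}\lesssim1$, and Cauchy--Schwarz gives $\sum_ke^{\rho\Lambda}|\hat f|\lesssim\nrm f_2$. By subadditivity and Young's inequality,
\begin{equation}\label{product}
\nrm{fg}_\sigma\lesssim\nrm f_\sigma\nrm g_2+\nrm f_2\nrm g_\sigma\qquad(\sigma\ge0).
\end{equation}
The same holds for $|\cdot|_\sigma$.

\emph{Coefficients.} The entries of $D\bar X$ have the form $B(a)=\tilde B(a/\mu)$, with $\tilde B$ bounded and holomorphic in a fixed strip. Hence, for fixed $C_0$ and large $\mu$,
\[
\sum_k|\hat B(k)|\lesssim1,\qquad\sum_k|\hat B(k)|\big(e^{C_0|k|}-1\big)\lesssim\mu^{-1}.
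\]
Each weight above changes by a factor at most $e^{C_0|k|}$ under a shift by $k$. So multiplication by $B$ is bounded in all these norms, and it commutes with the weights up to a relative error $O(\mu^{-1})$.

Likewise, for a multi-index $m\neq0$, multiplication by $(\rd^m\bar V)(\bar X)$ has norm at most $C^{|m|}m!\,\mu^{1-|m|}$. If $|\xi|_5\le1$, Taylor expansion in $\xi$ gives
\begin{equation}\label{composition}
|\bar V(X)-\bar V(\bar X)|_5\lesssim|\xi|_5,\qquad\nrm{D\bar V(X)U}_4\lesssim\nrm U_4.
\end{equation}

For $\xi=0$ the matrix $G$ is uniformly positive, and in general it differs from that value by $O(|\xi|_5)$ in $|\cdot|_4$. So if $|\xi|_5$ and $\mu^{-1}$ are small, the inner product of $\nrm\cdot_\sigma$ satisfies
\begin{equation}\label{coercive}
\brk{Gf,f}_\sigma\ge C^{-1}\nrm f_\sigma^2\qquad(2\le\sigma\le4).
\end{equation}
By the Lax--Milgram lemma, the pressure then obeys $\nrm{\nb p}_\sigma\lesssim\nrm F_\sigma$ for these $\sigma$.

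\emph{Transport.} On the spectrum of $c$, either $h|k_1|>\frac12$ or $h|k_2|>\frac12$. Together with $k\cdot\hat c=0$, this gives
\begin{equation}\label{c2}
|\hat c_2(k)|\le2h|k_1|\,|\hat c(k)|.
\end{equation}
Write $c\cdot\nb=c_1\rd_1+(c_2/h)\,h\rd_2$. Then \eqref{product} yields
\begin{equation}\label{transport}
\nrm{c\cdot\nb U}_\sigma\lesssim\nrm c_{\sigma+1}\nrm U_3+\nrm c_3\nrm U_{\sigma+1},
\end{equation}
with no negative power of $h$.

\medskip

Now set
\[
\mathcal E=\nrm U_4^2+\beta|\xi|_5^2,\qquad\mathcal K=\nrm U_{9/2}^2+\beta|\xi|_{11/2}^2,\qquad\delta=\beta^{1/4}.
\]
Initially $\mathcal E\lesssim\beta^2$. Suppose that $\mathcal E\le\beta^{3/2}$. Then $|\xi|_5\le\delta$ and $\nrm U_4\le\delta\beta^{1/2}$, so that $\nrm U_4|\xi|_{11/2}\le\mathcal K^{1/2}$. By \eqref{product},
\[
\nrm{MU}_4+\nrm c_4+|Jb|_4\lesssim\nrm U_4,\qquad\nrm{MU}_{9/2}+\nrm c_{9/2}+|Jb|_{9/2}\lesssim\mathcal K^{1/2}.
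\]
With \eqref{composition} and \eqref{transport}, this gives
\[
\nrm{c\cdot\nb U}_{7/2}+\nrm F_{7/2}+\nrm{M^{\mathsf T}\nb p}_{7/2}\lesssim\delta\mathcal K^{1/2}+\mathcal E^{1/2}.
\]

We pair the equation for $U$ with $U$ in $\nrm\cdot_4$, and the equation for $\xi$ with $\beta\xi$ in $|\cdot|_5$. The viscous term has the good sign by \eqref{coercive}. The term $Jb$ contributes at most $\beta|Jb|_{9/2}|\xi|_{11/2}\lesssim\beta^{1/2}\mathcal K$. Since $\rho'=-1/T$, we obtain
\[
\frac12\frac{d\mathcal E}{dt}+\frac1T\mathcal K\lesssim\mathcal E+\delta\mathcal K+\mathcal E^{1/2}\mathcal K^{1/2}.
\]
For small $\beta$ this implies $\mathcal E'\lesssim\mathcal E$. Hence $\mathcal E\lesssim\beta^2$ on $[0,T]$, which closes the bootstrap. The bounds on the time derivatives follow from \eqref{system}, because $h|k|\le\Lambda(k)$.

The same estimates hold when the two evolution equations are projected on finitely many Fourier modes. The truncated systems therefore have solutions on $[0,T]$, and a subsequence converges to a smooth solution of \eqref{system}.
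\end{proof}

In particular $\nrm{V-\bar V}_{L^2}=\nrm U_{L^2}\lesssim\beta$.

\subsection{Difference estimate}

Write $f=\calO(\eps)$ if $\nrm{(1+\Lambda)^jf(t)}_{L^2}\le C_j\eps$ for all $j$ and $t\le T$. This implies $\nrm f_{L^\infty}\lesssim\eps$. The class $\calO(\eps)$ is preserved by $\rd_1$ and by the fast derivative
\[
\rd_*=h\rd_2,
\]
and $\calO(\eps)\calO(\eps')=\calO(\eps\eps')$.

Call $B$ \emph{slow} if $\sum_k(1+|k|)^j|\hat B(k)|\le C_j$ for all $j$. Multiplication by a slow function also preserves $\calO(\eps)$. For $f=\calO(1)$ and slow $B$, we have
\begin{gather}
\Pi\rd_*f=\calO(h),\qquad\nrm{(1-\Pi)f}_{L^2}\le2\nrm{\rd_*f}_{L^2}+O(h),\label{gap}\\
\Pi f=0\ \Longrightarrow\ \Pi(Bf)=\calO(h).\label{gap2}
\end{gather}
Indeed, $|k_2|\le\Lambda(k)$ on the range of $\Pi$, which gives the first bound. The modes with $h|k_1|>\frac12$ contribute $\calO(h)$, which gives the second. For the same reason, $\Pi f=0$ implies $f=\rd_*\tilde f+\calO(h)$ with $\tilde f=\calO(1)$. Then $Bf=\rd_*(B\tilde f)+\calO(h)$, and \eqref{gap2} follows.

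Put
\[
g=J^{\mathsf T}J,\qquad\gamma=g_{11}=G_{22},\qquad\Gamma(t,a)=\int_0^t\gamma^{-1}dt'.
\]
By Lemma \ref{lem:analytic}, the functions $g,G,\gamma^{-1},\Gamma$ and their first time derivatives are slow; for $\gamma^{-1}$, use a Neumann series around $|\rd_1\bar X|^{-2}$. So are $\beta^{-1/2}\nb\gamma$, $\beta^{-1/2}\nb\Gamma$ and $E$. Moreover,
\begin{equation}\label{freeze}
|\gamma-N|+|\Gamma-\Gamma_0|\lesssim\beta^{1/2}+|a|/\mu\qquad\text{for }a\in[-\pi\mu,\pi\mu]^2.
\end{equation}
The fields $b,c,c_2/h$ and their first time derivatives are $\calO(\beta)$, by Lemma \ref{lem:analytic} and \eqref{c2}.

In the variable $a$, the advection-diffusion operator is
\[
\calL=\rd_t+c\cdot\nb-h^2\dv(G\nb\,\cdot).
\]
Since $\dv c=0$ and $G>0$,
\begin{equation}\label{L2}
\nrm{f(t)}_{L^2}\le\nrm{f(0)}_{L^2}+\int_0^t\nrm{\calL f}_{L^2}\,dt'.
\end{equation}
If $f,\rd_tf=\calO(1)$, then $\calL f=\rd_tf+c\cdot\nb f-\gamma\rd_*^2f+\calO(h)$. We use $h\le\beta^4$ freely below.

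\medskip

\noindent\emph{Step 1: the shear.} Let $\zeta=h(\curl w)\circ X$ and $q=\gamma c_1$. Since $(\curl w)\circ X=\curl(J^{\mathsf T}U)$ and $J^{\mathsf T}U=g(b+c)$, we have
\begin{equation}\label{zeta}
\zeta=-\rd_*q+\calO(h),
\end{equation}
and the time derivative of the error is also $\calO(h)$. The vorticity equation gives
\[
\calL\zeta=-hU\cdot(\nb\curl\bar V)(X)=\calO(h).
\]
Therefore $\calL\rd_*q=\calO(h)$. Commuting $\rd_*$ with $\calL$ and using $\rd_2c_2=-\rd_1c_1$, we find
\begin{equation}\label{Lq}
\rd_*\calL q=\rd_*c_1\,\rd_1q-\rd_1c_1\,\rd_*q+\calO(h)=c_1\,\rd_*c_1\,\rd_1\gamma+\calO(h)=\calO(\beta^{5/2}).
\end{equation}
By \eqref{gap2}, both $\Pi q$ and $\Pi\rd_tq$ are $\calO(h)$. By \eqref{gap}, so is $\Pi\,h^2\dv(G\nb q)$. Since $c\cdot\nb q=\calO(\beta^2)$, we conclude from \eqref{gap} and \eqref{Lq} that
\begin{equation}\label{Lq2}
\nrm{\calL q}_{L^2}\lesssim\beta^2.
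\end{equation}

From now on $Q$ and $Q_y$ are evaluated at $y=a_2/h$. By \eqref{freeze} and the decay of $E$, we have $\nrm{\calL(EQ_y(\tau))}_{L^2}\lesssim\beta^{1/2}$. Also $\zeta(0)=-\beta EQ_y(0)+\calO(h)$. Hence \eqref{L2} gives the first estimate below, and the second then follows from \eqref{zeta} and \eqref{gap}:
\begin{equation}\label{leading}
\nrm{\zeta+\beta EQ_y(\tau)}_{L^2}\lesssim\beta^{3/2},\qquad\nrm{q-\beta EQ(\tau)}_{L^2}\lesssim\beta^{3/2}.
\end{equation}

\medskip

\noindent\emph{Step 2: the vertical velocity.} The function $\Phi=\phi\circ X$ solves $\calL\Phi=0$. We compare it with an ansatz by writing
\[
\Phi=E-\Gamma q\,\rd_1E+r,\qquad r(0)=0.
\]
We have $\calL E=c_1\rd_1E+\calO(h)$ and $q\,\rd_t\Gamma=c_1$, so the terms of order $\beta$ cancel:
\begin{equation}\label{Lr}
\calL r=\Gamma\,\rd_1E\,\calL q+\frac\Gamma\gamma\,q^2\rd_1^2E+\calO(\beta^{5/2}).
\end{equation}
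By \eqref{L2} and \eqref{Lq2}, $\nrm r_{L^2}\lesssim\beta^2$.

The ansatz carries almost no helicity. Indeed, \eqref{zeta} and integration by parts give
\[
\brk{E,\zeta}=O(h),\qquad\brk{\Gamma q\,\rd_1E,\zeta}=-\tfrac12\brk{\Gamma\rd_1E,\rd_*(q^2)}+O(h)=O(h).
\]
With \eqref{leading}, this leaves
\begin{equation}\label{pairing}
\brk{\Phi,\zeta}(t)=-\beta\brk{r(t),EQ_y(\tau(t))}+O(\beta^{7/2}).
\end{equation}

\medskip

\noindent\emph{Step 3: the remainder.} Fix $t$, and for $t'\le t$ put
\[
z(t')=EQ_y\big(2\tau(t)-\tau(t')\big).
\]
As in Step 1, the formal adjoint of $\calL$ satisfies $\nrm{\calL^*z}_{L^2}\lesssim\beta^{1/2}$. Hence
\[
\brk{r(t),z(t)}=\int_0^t\brk{\calL r,z}\,dt'+O(\beta^{5/2}).
\]
We insert \eqref{Lr}. Up to $\calO(h)$, $z$ is the fast derivative of an $\calO(1)$ function. So, by integration by parts and \eqref{Lq}, the first term of \eqref{Lr} contributes $O(\beta^{5/2})$. In the second term we use \eqref{freeze} and \eqref{leading}. Writing $\tau=\tau(t)$ and $\tau'=\tau(t')$, we obtain
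\[
\brk{r(t),z(t)}=\beta^2\int_0^t\frac{\Gamma_0}N\int_{\bbT_\mu}E^3\rd_1^2E\;Q(\tau')^2Q_y(2\tau-\tau')\,da\,dt'+O(\beta^{5/2}).
\]
Since $E$ is band-limited, only the mean in $y$ contributes. A direct computation gives
\[
\frac1{2\pi}\int_0^{2\pi}Q(\tau',y)^2Q_y(2\tau-\tau',y)\,dy=\frac12\big(e^{-8\tau+2\tau'}-e^{-2\tau-4\tau'}\big).
\]
Also $\int E^3\rd_1^2E=-3\int E^2(\rd_1E)^2=-2+O(\mu^{-1})$. Thus
\[
\brk{r(t),z(t)}=\beta^2\calG(t)+O(\beta^{5/2}).
\]

Finally, $\int\phi\curl\bar V=O(1)$, because $\nrm\phi_{L^1}\le\nrm E_{L^1}$. Therefore $\int\phi\curl V=h^{-1}\brk{\Phi,\zeta}+O(1)$, and \eqref{pairing} proves Proposition \ref{prop}. \qed

\subsection{Completion of the proof}

For $m\ge2$, let $\mathcal U_m^\pm$ be the set of $u_0\in X^s$ for which there is $\nu<1/m$ such that $\pm\calD^\nu>m$ on $[1/m,m]$. These sets are open, by \eqref{balance} and continuous dependence. We show that they are dense.

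Let $(\bar v_0,\bar\theta_0)\in X^s$ be a trigonometric polynomial, with solution $(\bar v,\bar\theta)$, and take $T=m$. Fix $\beta$ so small that the factor $\calG+O(\beta^{1/2})$ in Proposition \ref{prop} has a positive lower bound on $[1/m,m]$. The condition $s<\sqrt3-1$ is equivalent to $1+s<(2-s)/s$. We can thus choose exponents $p$ and $d>0$ with
\[
1+s<p<\frac{2-s}s,\qquad2-p<d<1-s.
\]
Let $1/h$ be the integer part of $\mu^p$, let $\nu=h^2/\mu^2$, and set
\[
v_0=\bar v_0+\mu^{-1}w_0(\mu x),\qquad\theta_0=\bar\theta_0\pm\mu^dE(\mu x).
\]
The two perturbations have $H^s(\bbT^2)$ norms $O(\mu^{s(1+p)-2})$ and $O(\mu^{d+s-1})$. Both tend to zero as $\mu\to\infty$. In particular $\calH(u_0)$ stays bounded.

By linearity, $\theta=\tilde\theta\pm\mu^d\phi(t,\mu x)$, where $\tilde\theta$ solves the scalar equation with drift $v$ and datum $\bar\theta_0$. Proposition \ref{prop} gives $\nrm{v-\bar v}_{L^2}\lesssim\mu^{-2}$, and an energy estimate then gives $\nrm{\tilde\theta-\bar\theta}_{L^2}\lesssim\mu^{-2}$. The enstrophy does not increase, so $\nrm{\curl v}_{L^2}\lesssim\mu^{p-1}$. Hence
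\[
\Big|\int\tilde\theta\curl v\Big|\le\nrm{\nb\bar\theta}_{L^2}\nrm v_{L^2}+\nrm{\tilde\theta-\bar\theta}_{L^2}\nrm{\curl v}_{L^2}\lesssim1+\mu^{p-3}.
\]
By \eqref{hel2D} and Proposition \ref{prop},
\[
\calD^\nu(t)=\pm4\pi\beta^3\mu^{d-2}h^{-1}\big(\calG(t)+O(\beta^{1/2})\big)+O(1+\mu^{p-3}).
\]
Since $d+p-2>\max(0,p-3)$, the datum lies in $\mathcal U_m^\pm$ for large $\mu$. This proves density. Every datum in all the sets $\mathcal U_m^\pm$ satisfies \eqref{anomaly}, and by continuity in $\nu$ every real value is then attained along a sequence $\nu\to0$.

It remains to treat the energy. Let $\bar u_0\in X^s$ be a trigonometric polynomial. Its solutions $\bar u^\nu$ are uniformly Lipschitz on $[0,m]$. So there is $C(\bar u_0,m)$ with
\[
\nrm{u^\nu(t)-\bar u^\nu(t)}_{L^2}\le C(\bar u_0,m)\nrm{u_0-\bar u_0}_{L^2}\qquad(t\le m,\ \nu\le1).
\]
Let $\mathcal V_m$ be the set of $u_0$ for which the right side is less than $1/m$ for some such $\bar u_0$. It is open and dense.

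Each family $\bar u^\nu$ converges to a smooth Euler solution. So if $u_0$ lies in every $\mathcal V_m$, then $u^\nu$ is Cauchy in $C([0,t];L^2)$ as $\nu\to0$, and its limit has constant energy. By the energy balance, the energy dissipation tends to zero. Baire's theorem, applied to the sets $\mathcal U_m^\pm$ and $\mathcal V_m$, finishes the proof of Theorem \ref{thm:torus}. \qed

\section{Proof of the theorem on the whole space}\label{sec:space}

\subsection{Regularity above $2/3$}

We may assume $\sigma<1$. Let $S_j$ be the multiplier $\varphi(2^{-j}\xi)$, where $\varphi$ is smooth and radial, $0\le\varphi\le1$, $\varphi=1$ for $|\xi|\le1$ and $\varphi=0$ for $|\xi|\ge2$. The commutator estimate of \cite{CET} states that
\[
\Big|\int S_j(u\otimes u):\nb S_ju\,dx\Big|\lesssim2^{j(1-3\sigma)}\nrm u_{B^\sigma_{3,\infty}}^3.
\]
Subtracting the energy balance of $S_ju^\nu$ from that of $u^\nu$, we get
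\[
\nu\int_0^T\big(\nrm{\nb u^\nu}_{L^2}^2-\nrm{\nb S_ju^\nu}_{L^2}^2\big)dt\lesssim\nrm{u_0}_{L^2}^2-\nrm{S_ju_0}_{L^2}^2+2^{j(1-3\sigma)}.
\]
Multiply by $2^j$ and sum over $j\ge j_0$. This controls the frequencies above $2^{j_0+1}$, and the energy bound controls the others. We obtain
\[
\sup_{t\le T}|\calD^\nu(t)|\le2\nu\int_0^T\nrm{u^\nu}_{\dot H^{3/2}}^2dt\lesssim\nu2^{3j_0}+\int_{|\xi|\ge2^{j_0}}|\xi||\hat u_0|^2d\xi+2^{j_0(2-3\sigma)}.
\]
Letting $\nu\to0$ and then $j_0\to\infty$ proves (i).

\subsection{Choice of the building blocks}

Call a divergence-free datum in $C_c^\infty(\bbR^3)$ \emph{admissible} if its solutions exist on $[0,T]$ and are Lipschitz, uniformly in $\nu\in(0,1]$. By the usual energy estimates, they are then uniformly bounded in every $H^j$.

\begin{lemma}\label{lem:glue}
If $u_0$ and $w_0$ are admissible and $|y|$ is large, then $u_0+w_0(\cdot-y)$ is admissible. Its solution differs from $u^\nu+w^\nu(\cdot-y)$ by $o(1)$ in $C([0,T];H^3)$ as $|y|\to\infty$, uniformly in $\nu\in(0,1]$.
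\end{lemma}

\begin{proof}
The maps $(t,\nu)\mapsto u^\nu(t),w^\nu(t)$ are Lipschitz into $L^2$ and bounded in $H^5$. Their ranges are therefore precompact in $H^4$. So the two cross terms in the nonlinearity tend to zero in $H^3$ as $|y|\to\infty$, uniformly in $t$ and $\nu$. The $H^3$ energy estimate for the difference gives the claim.
\end{proof}

By the same compactness, $\calH(u^\nu+w^\nu(\cdot-y))-\calH(u^\nu)-\calH(w^\nu)\to0$ uniformly. For $0<\alpha<1$, let $Y_\alpha=L^2\cap C^\alpha\cap B^{2\alpha/3}_{3,\infty}$. These spaces decrease with $\alpha$ and contain $H^3$.

\begin{lemma}\label{lem:block}
Let $f\in C([0,T])$ with $f(0)=0$, and let $\eta>0$, $\alpha<1$. For every small enough $\nu_*>0$ there is an admissible datum $w_0$ such that
\[
\nrm{w_0}_{H^{1/2}}\le\eta,\qquad\sup_{\nu\le1,\,t\le T}\nrm{w^\nu(t)}_{Y_\alpha}\le\eta,\qquad\sup_{t\le T}|\calH(w^{\nu_*}(t))-f(t)|\le\eta.
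\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} For the background $\bar v_0=0$, formula \eqref{G} gives
\[
\calG(t)=\tfrac1{16}\big(e^{-2t}+(3-12t)e^{-6t}-4e^{-8t}\big).
\]
All but finitely many Taylor coefficients of this entire function are nonzero. Suppose that a finite measure on $(0,T]$ annihilates $\calG(\kappa\,\cdot)$ for all $\kappa>0$. Expanding in $\kappa$, we see that all its high moments vanish, so it is zero. By the Hahn--Banach theorem, the functions $\calG(\kappa\,\cdot)$ span a dense subspace of $\{f\in C([0,T]):f(0)=0\}$. In view of Lemma \ref{lem:glue}, it suffices to treat $f=\pm A\calG(\kappa\,\cdot)$ with $A,\kappa>0$.

\medskip

\noindent\emph{Step 2: a periodic flow.} Denote the average over a period by $[\,\cdot\,]$. For a periodic datum $W_0=(v_0,\theta_0)$, put
\[
\mathcal C(W_0)=[|v_0|^2]^{1/2}[|\nb v_0|^2]^{1/2}+[\theta_0^2]^{1/2}[|\nb\theta_0|^2]^{1/2}.
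\]
Apply Proposition \ref{prop} on $[0,\kappa T]$ with $\bar v_0=0$. Take for $v_0$ the shear of Section \ref{sec:torus}, and take $\theta_0=\mp h^{-1/2}E$. Then $\mathcal C\lesssim\mu^{-2}h^{-1}$, while the mean helicity is
\[
\pm2(2\pi\mu)^{-2}\beta^3h^{-3/2}\big(\calG+O(\beta^{1/2})\big).
\]
Given $\eps>0$, choose $\beta$ small and then $h$ small.

The scaling $W\mapsto\kappa\lambda W(\kappa t,x/\lambda)$ multiplies $\mathcal C$ and the mean helicity by the same factor, and we choose $\lambda$ to make the viscosity equal to $1$. We obtain $m>0$ and a smooth, mean-zero, periodic $2+\frac12$-dimensional datum $W_0$, whose solution $W$ with viscosity $1$ satisfies
\begin{equation}\label{pattern}
\mathcal C(W_0)\le\eps m,\qquad\big|[W\cdot\curl W](t)\mp m\calG(\kappa t)\big|\le\eps m\quad(t\le T).
\end{equation}
In the rest of the proof, constants may depend on $W_0$ and $\eps$ unless they are called absolute.

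\medskip

\noindent\emph{Step 3: cutting off.} For $\nu'>0$ and $\vartheta\in[0,1]$, let $W(t,x;\vartheta)$ be the periodic solution with viscosity $\nu'$ and datum $\vartheta W_0$. Let $P$ be its mean-zero pressure, and let $B=\curl(-\Delta)^{-1}W$, so that $\curl B=W$.

For bounded $\nu'$, all derivatives of $W,P,B$ in $(x,\vartheta)$ are bounded on $[0,T]$, by the two-dimensional theory. For large $\nu'$ they are $O(e^{-c\nu't})$, by energy estimates and Poincar\'e's inequality. So for each such derivative $\rd$,
\begin{equation}\label{uniform}
\sup_{t\le T}\nrm{\rd(W,P,B)}_{L^\infty}+\int_0^T\big(\nu'\nrm{\rd(W,B)}_{L^\infty}+\nrm{\rd_t\rd B}_{L^\infty}\big)dt\lesssim1
\end{equation}
uniformly in $\nu'>0$.

Take $\chi\in C_c^\infty(\bbR^3;[0,1])$ equal to $1$ on the unit cube, with support of measure at most $2$. For large $L$, define
\[
\bar w=\curl\big(B(t,x;\chi(x/L))\big)=W(t,x;\chi(x/L))+O(L^{-1}).
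\]
With the pressure $P(t,x;\chi(x/L))$, this field solves \eqref{NS} up to a residual $R$ supported in $|x|\lesssim L$. Each term of $R$ contains a derivative of $\chi(x/L)$. Hence \eqref{uniform} gives
\[
\int_0^T\nrm R_{W^{2,p}}\,dt\lesssim L^{3/p-1}.
\]

Let $w$ be the true solution with datum $\bar w(0)$, and let $z=w-\bar w$. Then
\begin{gather*}
\rd_tz+w\cdot\nb z+z\cdot\nb\bar w+\nb\pi=\nu'\Delta z-R,\\
-\Delta\pi=\dv\big(z\cdot\nb(2\bar w+z)+R\big)=\rd_iz_j\,\rd_j(2\bar w+z)_i+\dv R.
\end{gather*}
We use the first form of $\Delta\pi$ to bound $\nb\pi$, and the second for its derivatives. For $p=2,4$, the Calder\'on--Zygmund inequality and the $L^p$ energy estimate give
\[
\frac d{dt}\nrm z_{W^{2,p}}\lesssim\big(1+\nrm{\nb z}_{L^\infty}\big)\nrm z_{W^{2,p}}+\nrm R_{W^{2,p}}.
\]
Since $W^{2,4}\subset W^{1,\infty}$, for large $L$ the solution exists on $[0,T]$, with $\nrm z_{W^{2,4}}\lesssim L^{-1/4}$ and $\nrm z_{H^2}\lesssim L^{1/2}$. In particular, uniformly in $\nu'>0$,
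\begin{equation}\label{size}
\nrm w_{W^{1,\infty}}\lesssim1,\qquad\nrm w_{H^1}\lesssim L^{3/2}.
\end{equation}

For $\nu'=1$, averaging over periods gives
\[
L^{-3}\calH(w(t))\longrightarrow\int_{\bbR^3}[W\cdot\curl W](t;\chi(X))\,dX\qquad(L\to\infty),
\]
uniformly in $t$. Choose $\chi$ so that $\{0<\chi<1\}$ has small measure and $\{\chi=1\}$ is the unit cube. By \eqref{pattern}, for large $L$,
\begin{equation}\label{cut}
|\calH(w(t))\mp mL^3\calG(\kappa t)|\le2\eps mL^3.
\end{equation}
The datum $w(0)$ is linear in $W_0$. We split it into the parts coming from $v_0$ and from $\theta_0$, and apply $\nrm\cdot_{\dot H^{1/2}}^2\le\nrm\cdot_{L^2}\nrm{\nb\,\cdot}_{L^2}$ to each. For large $L$ this gives, with an absolute constant $C$,
\begin{equation}\label{cost}
\nrm{w(0)}_{\dot H^{1/2}}^2\le C\eps mL^3.
\end{equation}

\medskip

\noindent\emph{Step 4: rescaling.} Put $\ell=\sqrt{\nu_*}$ and define $L$ by $m\ell^4L^3=A$, so that $L\to\infty$ as $\nu_*\to0$. The field $w^\nu(t,x)=\ell w(t,x/\ell)$ solves \eqref{NS} with viscosity $\nu=\ell^2\nu'$, and its datum $w_0$ does not depend on $\nu$.

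This scaling multiplies $\calH$ and $\nrm\cdot_{\dot H^{1/2}}^2$ by $\ell^4$. So \eqref{cut} and \eqref{cost} become
\[
|\calH(w^{\nu_*}(t))-f(t)|\le2\eps A,\qquad\nrm{w_0}_{\dot H^{1/2}}^2\le C\eps A.
\]
By \eqref{size}, for all $\nu$,
\[
\nrm{w^\nu}_{L^\infty}\lesssim\ell,\qquad\nrm{\nb w^\nu}_{L^\infty}\lesssim1,\qquad\nrm{w^\nu}_{L^2}^2\lesssim\ell,\qquad\nrm{\nb w^\nu}_{L^2}^2\lesssim\ell^{-1}.
\]
Thus $w_0$ is admissible, $\nrm{w^\nu}_{L^3}\lesssim\ell^{2/3}$ and $\nrm{\nb w^\nu}_{L^3}\lesssim\ell^{-1/3}$. Interpolation gives
\[
\nrm{w^\nu}_{C^\alpha}\lesssim\ell^{1-\alpha},\qquad\nrm{w^\nu}_{B^\sigma_{3,\infty}}\lesssim\ell^{2/3-\sigma}.
\]
Taking first $\eps$ and then $\nu_*$ small proves the lemma.
\end{proof}

\subsection{Completion of the proof}

We recall the small data theorem of \cite{FK}. There is an absolute $c_0>0$ such that, if $\nrm{w_0}_{\dot H^{1/2}}\le c_0\nu$, then the solution is global and its $L^2$ and $\dot H^{1/2}$ norms do not increase.

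Let $(f_n)$ be dense in $\{f\in C([0,T]):f(0)=0\}$, and let $\alpha_n\uparrow1$. We construct admissible data $u_{n,0}$ and viscosities $\nu_n$ by induction, starting from $u_{0,0}=0$ and $\nu_0=1$.

The solutions $u_{n-1}^\nu$ are uniformly bounded in $H^2$, so \eqref{balance} shows that their helicity dissipation is $O(\nu)$. We choose $\nu_n\le\nu_{n-1}/2$ so small that
\begin{equation}\label{old}
\sup_{t\le T}|\calH(u_{n-1}^{\nu_n}(t))-\calH(u_{n-1,0})|\le2^{-n},
\end{equation}
and that Lemma \ref{lem:block} applies with
\[
f=-f_n,\qquad\alpha=\alpha_n,\qquad\eta=2^{-n}\min(1,c_0\nu_{n-1}),\qquad\nu_*=\nu_n.
\]
Call the resulting datum $w_{n,0}$. By Lemma \ref{lem:glue}, after a large translation of $w_{n,0}$, the datum $u_{n,0}=u_{n-1,0}+w_{n,0}$ is admissible and satisfies
\begin{equation}\label{new}
\nrm{u_n^\nu-u_{n-1}^\nu-w_n^\nu}_{H^3}+|\calH(u_n^\nu)-\calH(u_{n-1}^\nu)-\calH(w_n^\nu)|\le2^{-n}
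\end{equation}
for all $t\le T$ and $\nu\le1$.

Put $u_0=\sum_nw_{n,0}\in H^{1/2}$. By \eqref{new}, the sequence $u_n^\nu$ converges in $L^\infty_tY_\alpha$ for each $\alpha<1$, with bounds independent of $\nu$. The small data theorem gives
\begin{equation}\label{late}
\sup_{t\le T}\nrm{w_j^\nu(t)}_{H^{1/2}}\lesssim2^{-j}\qquad\text{whenever }\nu\ge\nu_{j-1}.
\end{equation}
So for fixed $\nu$, the sequence also converges in $C([0,T];H^{1/2})$. Its limit $u^\nu$ is a bounded mild solution with datum $u_0$, and hence it is the Fujita--Kato solution. This proves the existence and the uniform bounds in (ii).

Finally take $\nu=\nu_n$, and sum the helicity estimate in \eqref{new} over the indices $j\ge n$. The first $n-1$ blocks are controlled by \eqref{old}, and the blocks $j>n$ by \eqref{late}. The $n$-th block has helicity $-f_n(t)+O(2^{-n})$. Therefore
\[
\sup_{t\le T}|\calD^{\nu_n}(t)-f_n(t)|\lesssim2^{-n}.
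\]
Every continuous $f$ with $f(0)=0$ is the uniform limit of a subsequence of $(f_n)$. This finishes the proof of Theorem \ref{thm:space}. \qed

\end{document}
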